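\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\title{The Ramsey number of an arbitrary graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ramsey number $r(H)$ of a graph $H$ with $n$ vertices and degeneracy $d$ satisfies $\log r(H) = \Omega(d + \log n)$. Conlon, Fox and Sudakov conjectured that this is the correct order for every graph, and the conjecture was known to hold up to a factor of $\log^2 d$. We prove that $\log r(H) \leq (d + \log n)(\log \log n)^{1 + o(1)}$. The main new tool is an embedding lemma for nearly complete graphs in which no large pair of sets is extremely sparse.
\end{abstract}

\section{Introduction}

For a graph $H$, the {\it Ramsey number} $r(H)$ is the least $N$ such that every red/blue colouring of the edges of $K_N$ has a monochromatic copy of $H$. For complete graphs it grows exponentially \cite{E47, ES35}, though the base of the exponential is unknown even after the recent progress in \cite{CGMS}. One may therefore hope to determine $\log r(H)$, up to a constant factor, for other graphs as well.

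Conlon \cite{C13} showed that a graph with $n$ vertices, none isolated, and density $\rho$ has $\log r(H) = O(\sqrt{\rho} \log(2/\rho) n)$, and he obtained similar estimates for graphs of given maximum degree and for random graphs. The logarithmic factors have since been removed. Sudakov \cite{S11} proved that $\log r(H) = O(\sqrt{m})$ for graphs with $m$ edges and no isolated vertices. Dragani\'c and Sudakov \cite{DS} proved that $r(H) \leq 2^{O(\Delta)} n$ for graphs of maximum degree $\Delta$, and they obtained both bounds for any fixed number of colours.

These results are sharp for the worst graph with the given parameters. For a particular graph with irregular degrees they can be far from the truth. The parameter that should matter is the {\it degeneracy} $d$, the largest minimum degree of a subgraph of $H$. A random colouring gives $r(H) \geq 2^{(d-1)/2}$, and clearly $r(H) \geq n$. Conlon, Fox and Sudakov \cite{CFS15} conjectured that these two bounds tell the whole story, in the sense that
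\begin{equation} \label{Conj}
\log r(H) = \Theta(d + \log n)
\end{equation}
for every graph $H$. This would contain all of the two-colour estimates for $\log r(H)$ above. Sudakov \cite{S11} suggested the even stronger bound $r(H) \leq 2^{O(d)} n$.

Lee \cite{L17} proved that $r(H)$ is linear in $n$ for fixed $d$, and Chen and Lin \cite{CL} showed that $r(H) \leq 2^{O(d \chi(H))} n \leq 2^{O(d^2)} n$. For denser graphs, the best general estimate came from the greedy method of Graham, R\"odl and Ruci\'nski \cite{GRR00}. It gives $\log r(H) = O((d \log d + \log n) \log d)$ for $d \geq 2$ (see \cite{CFS15, FS09}). When $d$ is a power of $n$, this misses (\ref{Conj}) by a factor of order $\log^2 n$. We do not prove the conjecture, but we reduce the gap to $(\log \log n)^{1+o(1)}$ for all graphs.

\begin{theorem} \label{Main}
There is a constant $C$ such that, if $H$ has $n$ vertices and degeneracy $d \geq 1$ and $\ell = 100 + \min\{d, \log(n/d)\}$, then
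\[\log r(H) \leq C (d + \log n) \log \ell \, (\log \log \ell)^2.\]
\end{theorem}

To describe the proof, we need two definitions. For non-empty vertex sets $A$ and $B$, which may overlap, let $d(A,B)$ be the proportion of pairs in $A \times B$ which are edges. A graph on vertex set $V$ is {\it $(K, \delta)$-dense} if $d(A,B) \geq \delta$ whenever $|A|, |B| \geq e^{-K}|V|$. It is {\it $\epsilon$-complete} if every vertex has at least $(1 - \epsilon)|V|$ neighbours.

The greedy method embeds $H$ in a large $(K, e^{-L})$-dense graph once $K$ is about $dL + \log n$. The factor $L$ appears because each edge of $H$ may shrink a set of candidates by a factor $e^{-L}$. We show that this factor can be avoided if the host graph is nearly complete.

\begin{theorem} \label{Embed}
There is a constant $L_0$ such that the following holds for $L \geq L_0$ and $k \geq L^4$. Let $G$ be an $L^{-14}$-complete, $(k, e^{-L})$-dense graph with between $e^{2k}$ and $e^{kL^2}$ vertices. Then $G$ contains every graph with degeneracy at most $k$ and at most $e^k$ vertices.
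\end{theorem}

Here $k$ may be arbitrarily large compared with $L$, so the minimum degree alone does not guarantee that $k$ vertices have a common neighbour.

In Section \ref{Tools}, we adapt the clique method of Dragani\'c and Sudakov \cite{DS} to show that it suffices to find a large set in which one colour is $\ell^{-3}$-complete. Together with greedy embedding, this already gives (\ref{Conj}) up to a factor $\log^2 \ell$. Section \ref{Potential} introduces the potential function behind Theorem \ref{Embed}, which is proved in Section \ref{EmbedSection}. In Section \ref{MainSection}, we use it to save almost a further factor of $\log \ell$ and so prove Theorem \ref{Main}. The plan of alternating between embedding attempts and passing to more unbalanced subsets comes from \cite{C13, S11}; see also \cite{BMSW}. We end with some open problems. Logarithms are natural unless a base is shown, and we ignore rounding where it is harmless. We write $N(F)$ for the common neighbourhood of $F$, so that $N(\emptyset)$ is the whole vertex set.

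\section{Unbalanced colourings} \label{Tools}

The first two lemmas are standard and go back to \cite{GRR00}. Recall that the vertices of a graph of degeneracy $d$ can be ordered so that each has at most $d$ earlier neighbours. Throughout this section, $H$ has $n$ vertices and degeneracy $d \geq 1$.

\begin{lemma} \label{Greedy}
If $0 < \delta < 1$ and $K \geq d \log(1/\delta) + \log (2n)$, then every $(K, \delta)$-dense graph on $N \geq e^K$ vertices contains $H$.
\end{lemma}

\begin{proof}
Embed the vertices in a degeneracy order, ensuring that if an unembedded vertex has $i$ embedded neighbours, then their images have at least $\delta^i N$ common neighbours. By density, each later neighbour of the current vertex rules out fewer than $e^{-K} N \leq \delta^d N/(2n)$ images. At least $\delta^d N/2 \geq n$ candidates remain, so one of them is unused.
\end{proof}

\begin{lemma} \label{Halving}
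Let $K \geq 1$, $0 < \delta \leq 1/200$, $N_0 \geq 1/\delta$ and $c = 10 K \log(1/\delta)$. Suppose that, in a two-coloured complete graph, no set of at least $N_0$ vertices is $(K, \delta)$-dense in both colours. Then every set $U$ with $|U| \geq e^c N_0$ has a subset of size at least $e^{-c}|U|$ in which one colour is $200\delta$-complete.
\end{lemma}

\begin{proof}
Let $a = 2e^K$. The red density of a probability measure $\nu$ is the probability that two independent samples from $\nu$ form a red edge, and similarly for blue. We claim that every $U$ with $|U| \geq a^{i+j} N_0$ supports a probability measure, with all weights at most $a^{i+j}/|U|$, which has red density at most $2^{-i} + 4\delta$ or blue density at most $2^{-j} + 4\delta$.

If $i = 0$ or $j = 0$, take the uniform measure. Otherwise, there are $A, B \subseteq U$ of size at least $e^{-K}|U|$ with density less than $\delta$ in one colour, say red. At least half of the vertices of $A$ have at most $2\delta|B|$ red neighbours in $B$. Apply induction to these vertices, with parameters $(i-1, j)$, to get $\nu_1$. At least half of the vertices of $B$ have a red neighbourhood of $\nu_1$-measure at most $4\delta$. Apply induction to these to get $\nu_2$. If $\nu_1$ or $\nu_2$ satisfies the blue alternative, we are done. If not, $(\nu_1 + \nu_2)/2$ has red density at most $2^{-i} + 4\delta$. This proves the claim.

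Now take $i = j = \lceil \log_2(1/\delta) \rceil$ and $s = a^{-2j}|U| \geq 4e^{-c}|U|$. We obtain $\nu$ with weights at most $1/s$ and density at most $5\delta$ in, say, red. Keep each vertex $z$ independently with probability $s\nu(z)$. By the inequalities of Chebyshev and Markov, some outcome has at least $s/2$ vertices and red degree sum at most $10\delta s^2$. Delete the vertices of red degree greater than $40\delta s$. The remaining set $W$ has $|W| \geq s/4 \geq 1/\delta$, and its blue degrees are at least $|W| - 1 - 160\delta|W| \geq (1 - 200\delta)|W|$.
\end{proof}

The next lemma is the argument of Dragani\'c and Sudakov \cite{DS}, run on one layer of $H$ after another.

\begin{lemma} \label{Cliques}
Suppose that $V(H)$ is partitioned into $W_1, \dots, W_p$ so that each vertex of $W_j$ has at most $D$ neighbours in $W_1 \cup \dots \cup W_j$. Let $M = 5Dp$. If a graph $G$ on $N > (Mn)^2$ vertices has at least $N^{M-D}$ cliques of order $M$, then it contains $H$.
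\end{lemma}

\begin{proof}
Given vertex sequences $w = (w_1, \dots, w_M)$ and $y = (y_1, \dots, y_D)$, consider for each $i$ the nested sets $N(w_{i+1}, \dots, w_M, y_1, \dots, y_r)$, $0 \leq r \leq D$. We say that $y$ {\it blocks} $i$ if one of these sets has fewer than $n$ elements and contains $w_i$. Given $y$ and $w_{i+1}, \dots, w_M$, this happens for fewer than $n$ choices of $w_i$. Choosing $w$ backwards, we see that the number of $w$ for which some $y$ blocks at least $4D$ indices is at most
\[N^D M^{4D} n^{4D} N^{M - 4D} < N^{M-D}.\]
We may therefore fix a clique $w$ for which every $y$ blocks fewer than $4D$ indices.

We embed $W_j$ during the rounds $i$ with $5D(j-1) < i \leq 5Dj$. In round $i$, the candidates for an unembedded $v \in W_j$ are the common neighbours of $w_{i+1}, \dots, w_M$ and of the images of the embedded neighbours of $v$. Among the vertices with at least $n$ candidates, take a maximal independent set and map its members to distinct unused candidates. Note that $w_i$ is always a candidate in round $i$.

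Suppose that $v \in W_j$ survives all $5D$ of its rounds. Whenever it has at least $n$ candidates, one of its neighbours is embedded, and this happens at most $D$ times. List the images of the embedded neighbours of $v$ in the order in which they were chosen, and extend the list arbitrarily to a sequence $y$ of length $D$. Then $y$ blocks each of the other rounds. There are at least $4D$ of these, a contradiction.
\end{proof}

To find the cliques, we use the theorem of Erd\H{o}s and Szemer\'edi \cite{ES72}. It states that there is a constant $c_0$ such that, if $0 < \eta \leq 1/2$ and $R \geq \eta^{-1} e^{c_0 M \eta \log(1/\eta)}$, then every two-colouring of $K_R$ in which one colour has at most $\eta \binom{R}{2}$ edges has a monochromatic $K_M$.

\begin{lemma} \label{Finish}
There is a constant $C_1$ such that the following holds whenever $\ell \geq 2$ and $\ell \geq \min\{d, \log(n/d)\}$. If $\log N \geq C_1(d + \log n + \ell \log \ell)$, then every two-colouring of $K_N$ in which one colour is $\ell^{-3}$-complete has a monochromatic copy of $H$.
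\end{lemma}

\begin{proof}
If $\ell \geq d$, then any $d$ vertices have at least $N/2 \geq n$ common neighbours in the dense colour, and we embed $H$ greedily. So suppose that $\ell \geq \log(n/d)$.

Let $U_0 = V(H)$ and let $U_{j+1}$ be the set of vertices of degree greater than $4d$ in $H[U_j]$. Then $|U_{j+1}| \leq |U_j|/2$, and $U_{j+1}$ is empty once $|U_j| \leq 4d$. In reverse order, the sets $U_j \setminus U_{j+1}$ form a partition as in Lemma \ref{Cliques}, with $D = 4d$ and $p \leq 2\ell$. Put $M = 5Dp$ and $\eta = 2\ell^{-3}$, and take the least $R$ allowed by the Erd\H{o}s--Szemer\'edi theorem. Then $\log R = O(\log \ell + d/\ell)$, so for large $C_1$ we have $N \geq 4R^{5p}$ and $N > (Mn)^2$.

In at least half of all $R$-sets, the sparse colour has at most $\eta \binom{R}{2}$ edges. Each such set contains a monochromatic $K_M$. By double counting, one colour has at least
\[\frac{1}{4} \binom{N}{M} \Big/ \binom{R}{M} \geq \frac{1}{4} \left(\frac{N}{R}\right)^M \geq N^{M-D}\]
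cliques of order $M$, and Lemma \ref{Cliques} applies.
\end{proof}

\section{A potential for candidate sets} \label{Potential}

The greedy method measures a candidate set by its size. We shall instead measure how much of it would survive many further neighbours, drawn from an unfavourable distribution. Even when a single vertex removes most of the set, this quantity will usually change very little.

For probability measures $Q$ and $P$ on a countable set, let $D(Q \| P) = \sum_x Q(x) \log (Q(x)/P(x))$ be the relative entropy. It is non-negative and convex in $Q$, and every event $E$ with $P(E) > 0$ satisfies
\begin{equation} \label{Event}
Q(E) \log(1/P(E)) \leq D(Q \| P) + 1.
\end{equation}

Let $G$ be a graph on $V$, let $\mu$ be the uniform measure on $V$ and write $D(w) = D(w \| \mu)$. For a probability measure $w$ on $V$, let $\bar{w}(z) = w(V \setminus N(z))$ be the mass of the non-neighbours of $z$. For two such measures, put
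\[\langle w, \nu \rangle = \sum_z \nu(z) \bar{w}(z) = \sum_y w(y) \bar{\nu}(y).\]
Fix $h \geq 1$ and $0 < \theta \leq 1/2$, and let $\lambda = 2h/\theta$. Let $\mathcal{W}$ be the convex set of probability measures $w$ with $w \leq e^h \mu$ pointwise. Note that $D(w) \leq h$ for $w \in \mathcal{W}$. For $S \subseteq V$, define
\[Z_S(w) = \sum_{z \in S} \mu(z) e^{-\lambda \bar{w}(z)}, \qquad \Psi(S) = \Psi_{h, \theta}(S) = \max_{w \in \mathcal{W}} \big( - \log Z_S(w) - D(w) \big),\]
with $\Psi(\emptyset) = \infty$. For non-empty $S$, fix a maximiser $w$ and define the {\it equilibrium measure} $\nu$ on $S$ by $\nu(z) = \mu(z) e^{-\lambda \bar{w}(z)}/Z_S(w)$. A vertex $x \in V$ is {\it heavy} if $\bar{\nu}(x) > \theta$.

\begin{lemma} \label{Basic}
With this notation, the following hold.
\begin{enumerate}
\item[(a)] $\mu(S) \geq e^{-\Psi(S)}$. If $G$ is $\epsilon$-complete, then $\Psi(V) \leq \epsilon \lambda$.
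\item[(b)] For every $w' \in \mathcal{W}$,
\begin{equation} \label{Opt}
\lambda \langle w', \nu \rangle - D(w') + D(w' \| w) \leq \lambda \langle w, \nu \rangle - D(w) = \Psi(S) - D(\nu).
\end{equation}
\item[(c)] $D(\nu) \leq \Psi(S)$. If $\Psi(S) \leq h$, then the heavy vertices have $\mu$-measure less than $e^{-h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part of (a) follows from $e^{-\Psi(S)} \leq Z_S(\mu) \leq \mu(S)$. For the second, Jensen's inequality gives $Z_V(w') \geq e^{-\lambda \langle w', \mu \rangle} \geq e^{-\epsilon \lambda}$ for all $w'$.

For (b), note that $w$ has full support, since otherwise the objective would have derivative $+\infty$ in the direction of $\mu$. Its derivative in the direction $w' - w$ is
\[\lambda \langle w', \nu \rangle - \lambda \langle w, \nu \rangle - \big(D(w') - D(w' \| w) - D(w)\big),\]
and this is at most zero. The equality in (\ref{Opt}) holds because $D(\nu) = -\lambda \langle w, \nu \rangle - \log Z_S(w)$.

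Taking $w' = \mu$ in (\ref{Opt}) gives $D(\nu) \leq \Psi(S)$. If the heavy vertices had measure at least $e^{-h}$, then the uniform measure $w'$ on them would lie in $\mathcal{W}$ and satisfy $\lambda \langle w', \nu \rangle > 2h$. But (\ref{Opt}) gives $\lambda \langle w', \nu \rangle \leq h + \Psi(S)$.
\end{proof}

The following lemma is the heart of the paper. If many vertices increase the potential noticeably, we amplify this small effect by random sampling until it produces a very sparse pair of sets. This is similar in spirit to Lovett's passage from discrepancy to nearly monochromatic rectangles \cite{L16}.

\begin{lemma} \label{Step}
Let $L \geq 3$ and $e^{-L} \leq \theta \leq 1/2$, and suppose that $G$ is $(70hL, e^{-L})$-dense. If $\Psi(S) \leq h$, then every $x \in V$ outside a set of $\mu$-measure at most $2e^{-h}$ satisfies
\[\Psi(S \cap N(x)) \leq \Psi(S) + 32 \theta L.\]
\end{lemma}

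\begin{proof}
Let $w$ and $\nu$ be the maximiser and equilibrium measure for $S$, and put $\gamma = 32\theta L$. Call $x$ {\it bad} if it is not heavy and $\Psi(S \cap N(x)) > \Psi(S) + \gamma$. By Lemma \ref{Basic}(c), it suffices to show that the bad vertices have measure less than $e^{-h}$.

\medskip
\noindent{\it A measure which avoids $N(x)$.} Fix a bad $x$. Since $x$ is not heavy, $S \cap N(x)$ is non-empty. Let $w_x$ be its maximiser and let $D_x = D(w_x \| w)$. By (\ref{Opt}), $D_x \leq 2h$. The function
\[T(z) = \lambda \big( \bar{w}_x(z) - \bar{w}(z) - \langle w_x, \nu \rangle + \langle w, \nu \rangle \big)\]
has mean zero under $\nu$. From the definitions,
\[\Psi(S \cap N(x)) - \Psi(S) = \lambda \langle w_x, \nu \rangle - \lambda \langle w, \nu \rangle - D(w_x) + D(w) - \log \sum_{z \in N(x)} \nu(z) e^{-T(z)}.\]
By (\ref{Opt}), the first four terms on the right sum to at most $-D_x$. Hence $\sum_{z \in N(x)} \nu(z) e^{-T(z)} \leq e^{-\gamma - D_x}$.

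Let $\tau = \tau_x$ be the power of $2$ with $\gamma/4 < \tau(\gamma + D_x) \leq \gamma/2$. Then $\tau \leq 1/2$ and $\tau D_x \leq \gamma/2$. Also $1/\tau \leq 4 + 8h/\gamma \leq e^{2hL}$, so $\tau$ takes at most $e^{2hL}$ values. By the concavity of $t \mapsto t^{\tau}$,
\begin{equation} \label{Inside}
\sum_{z \in N(x)} \nu(z) e^{-\tau T(z)} \leq e^{-\gamma/4}.
\end{equation}
Let $\beta = \bar{\nu}(x) \leq \theta$. By (\ref{Inside}) and Jensen's inequality, the mean of $\tau T$ under $\nu$ conditioned on $N(x)$ is at least $\gamma/4 + \log(1 - \beta) \geq 6\theta L$. Since $T$ has mean zero and $1 - \beta \geq 1/2$, it follows that $\sum_{z \notin N(x)} \nu(z) \tau T(z) \leq -3\theta L$. In particular, $\beta > 0$. Using Jensen's inequality again,
\begin{equation} \label{Outside}
\sum_{z \notin N(x)} \nu(z) e^{-\tau T(z)} \geq \beta e^{3\theta L/\beta} \geq \theta e^{3L} \geq e^{2L},
\end{equation}
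since $\beta e^{3\theta L/\beta}$ is decreasing for $0 < \beta \leq \theta$. Let $\nu_x$ be the probability measure proportional to $\nu e^{-\tau T}$. By (\ref{Inside}) and (\ref{Outside}),
\begin{equation} \label{Avoid}
\nu_x(N(x)) \leq e^{-2L}.
\end{equation}
If we put $u = (1 - \tau) w + \tau w_x \in \mathcal{W}$, then $\nu_x(z) = \mu(z) e^{-\lambda \bar{u}(z)}/Z_S(u)$ for $z \in S$. Moreover,
\begin{equation} \label{Mass}
Z_S(u) \geq e^{-\Psi(S) - D(u)} \geq e^{-2h}, \qquad \lambda \langle u, \nu_x \rangle = -\log Z_S(u) - D(\nu_x) \leq 2h.
\end{equation}

\medskip
\noindent{\it Removing the dependence on $x$.} Let $Y$ be a random multiset of vertices whose multiplicities are independent Poisson variables. Write $P$ for its law when the means are $\tau \lambda w(y)$, and $P_x$ for its law when they are $\tau \lambda w_x(y)$. Define a measure $\rho_Y \leq \mu$ by
\[\rho_Y(z) = \mu(z) e^{-(1 - \tau) \lambda \bar{w}(z)} \quad \text{for } z \in S \cap N(Y),\]
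and $\rho_Y(z) = 0$ otherwise. Both $P$ and $\rho_Y$ depend on $x$ only through $\tau$.

Since $P_x(z \in N(Y)) = e^{-\tau \lambda \bar{w}_x(z)}$, the formula
\[Q(Y, z) = P_x(Y) \rho_Y(z)/Z_S(u)\]
defines a probability measure under which $z$ has law $\nu_x$. Given $Y$, the law of $z$ is $\rho_Y/\rho_Y(V)$. Say that $Y$ {\it suits} $x$ if
\[\rho_Y(V) \geq \tfrac{1}{4} e^{-2h} \quad \text{and} \quad \rho_Y(N(x)) \leq \tfrac{1}{2} e^{-L} \rho_Y(V).\]
Under $Q$, the first condition fails with probability at most $1/4$, by (\ref{Mass}). The second fails with probability at most $2e^{-L} \leq 1/4$, by (\ref{Avoid}) and Markov's inequality. So $Y$ suits $x$ with $Q$-probability at least $1/2$.

We now compare $Q$ with $P$. Given $z$, the multiplicities under $Q$ are independent Poisson variables, with mean $\tau \lambda w_x(y)$ for $y \in N(z)$ and mean zero otherwise. The relative entropy of a Poisson law of mean $a$ with respect to one of mean $b$ is $a \log(a/b) - a + b \geq 0$. Thus $D(P_x \| P) = \tau \lambda D_x$, and setting the means outside $N(z)$ to zero adds at most $\tau \lambda \bar{w}(z) \leq \lambda \bar{u}(z)$. By convexity and (\ref{Mass}), the law of $Y$ under $Q$ has relative entropy at most
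\[\tau \lambda D_x + \lambda \langle u, \nu_x \rangle \leq \lambda \gamma/2 + 2h \leq 33hL\]
with respect to $P$. By (\ref{Event}), $P(Y \text{ suits } x) \geq e^{-67hL}$.

\medskip
\noindent{\it The sparse pair.} Suppose that the bad vertices have measure at least $e^{-h}$. Restrict to the most popular value of $\tau$ and average over $P$. We find a single $Y$ which suits every vertex of a set $A$ with $\mu(A) \geq e^{-h - 2hL - 67hL} \geq e^{-70hL}$. Let $f(z)$ be the proportion of $A$ adjacent to $z$, so that $\sum_z \rho_Y(z) f(z) \leq \frac{1}{2} e^{-L} \rho_Y(V)$. The set $B = \{z : f(z) < e^{-L}\}$ then has
\[\mu(B) \geq \rho_Y(B) \geq \tfrac{1}{2} \rho_Y(V) \geq \tfrac{1}{8} e^{-2h} \geq e^{-70hL}.\]
But $d(A,B) < e^{-L}$, contradicting the density of $G$.
\end{proof}

\section{Embedding in nearly complete graphs} \label{EmbedSection}

In this section, we prove Theorem \ref{Embed}. Let $G$, $k$ and $L$ be as in that theorem, and set
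\[h = k/L^2, \qquad \theta = L^{-4}, \qquad \theta' = L^{-12}, \qquad \Psi = \Psi_{h, \theta}, \qquad \Psi' = \Psi_{2h, \theta'}.\]
The symbols $\lambda$, $\mathcal{W}$ and $Z_S$ refer to $\Psi$. Note that $h \geq \sqrt{k} \geq L^2$. All inequalities below hold once $L$ is sufficiently large. In particular, $140hL \leq k$, so Lemma \ref{Step} applies to both potentials.

The exceptional set in Lemma \ref{Step} is too large for a union bound over $e^k$ neighbours. We therefore cut the target graph into pieces of smaller maximum degree, and handle the edges between pieces by a form of dependent random choice (see \cite{FS11}). The next lemma ensures that the resulting common neighbourhoods have small potential.

\begin{lemma} \label{DRC}
If $\Psi'(S) \leq h/L$, then there is $S^+ \subseteq S$ such that $\Psi'(S^+) \leq \Psi'(S) + 32h/L^4$ and $\Psi(S \cap N(F)) \leq h/4$ for every $F \subseteq S^+$ with $|F| \leq 2k$.
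\end{lemma}

\begin{proof}
Let $\nu$ be the equilibrium measure of $S$ for $\Psi'$, so that $D(\nu) \leq h/L$. The set where $\nu > e^{h/100} \mu$ has $\mu$-measure at most $e^{-h/100}$, so by (\ref{Event}) its $\nu$-measure is at most $1/2$. Conditioning $\nu$ on the complement gives a probability measure $\sigma$ on $S$ with $\sigma \leq 2\nu$ and $\sigma \leq 2e^{h/100} \mu$.

Let $M = kL^5$ and choose $x_1, \dots, x_M$ independently from $\sigma$. Let $\xi$ be their empirical measure and let $S^+ = S \cap N(x_1, \dots, x_M)$. We show that each of the following three events has probability at least $3/4$.

\medskip
(i) {\it $\Psi'(S^+) \leq \Psi'(S) + 32 M \theta' L = \Psi'(S) + 32h/L^4$.}

Apply Lemma \ref{Step} to $\Psi'$ once for each $x_i$. As long as no step has failed, the potential is below $2h$ and the next step fails with probability at most $2e^{h/100} \cdot 2e^{-2h} \leq 1/(4M)$.

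\medskip
(ii) {\it For every $w \in \mathcal{W}$, at least half of the $x_i$ satisfy $\lambda \bar{w}(x_i) \leq h/10$.}

By Lemma \ref{Basic}(c), every $y$ outside a set of measure $e^{-2h}$ has $\bar{\sigma}(y) \leq 2\theta'$. For such $y$, the usual binomial tail bound gives
\[\mathbb{P}\big(\bar{\xi}(y) \geq \theta/100\big) \leq (200 e \theta'/\theta)^{M\theta/100} \leq e^{-2h}.\]
By Markov's inequality, with probability at least $3/4$ the set of $y$ with $\bar{\xi}(y) \geq \theta/100$ has $\mu$-measure at most $8e^{-2h}$. In that case every $w \in \mathcal{W}$ has $\langle w, \xi \rangle \leq \theta/100 + 8e^{-h} \leq \theta/50$. The average of $\lambda \bar{w}(x_i)$ is then at most $h/25$, which implies (ii).

\medskip
Call $F \subseteq V$ {\it poor} if $|F| \leq 2k$ and $\Psi(S \cap N(F)) > h/4$. For each poor $F$, fix in advance some $w_F \in \mathcal{W}$ with $Z_{S \cap N(F)}(w_F) \leq e^{-h/4}$, and let
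\[E_F = \{z \in S \cap N(F) : \lambda \bar{w}_F(z) \leq h/10\}.\]

(iii) {\it For every poor $F$, fewer than half of the $x_i$ lie in $E_F$.}

We have $\mu(E_F) \leq e^{h/10 - h/4}$, so $\sigma(E_F) \leq e^{-h/8}$. The probability of failure for a given $F$ is therefore at most $2^M e^{-Mh/16} \leq e^{-k^2L^3/20}$. There are at most $(|V| + 1)^{2k} \leq e^{3k^2L^2}$ choices for $F$, so a union bound suffices.

\medskip
Fix an outcome satisfying all three events. If some $F \subseteq S^+$ were poor, then every $x_i$ would lie in $S \cap N(F)$. By (ii), at least half of them would lie in $E_F$, contradicting (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Embed}]
Let $H$ have degeneracy at most $k$ and at most $e^k$ vertices. Put $R = e^{h/2}/4$ and $J = 5L^2$.

We first define sets $V(H) = U_0 \supseteq U_1 \supseteq \cdots$. Given $U_j$, start with the $b \leq 2k|U_j|/R$ vertices of degree greater than $R$ in $H[U_j]$. Then, for as long as possible, add a vertex of $U_j$ with more than $2k$ neighbours in the current set. Call the result $U_{j+1}$. If $a$ vertices were added, then $2ka \leq e(H[U_{j+1}]) \leq k(a + b)$, so $a \leq b$. Hence $|U_{j+1}| \leq 4k|U_j|/R \leq e^{-h/4}|U_j|$, and $U_J$ is empty. The set $W_j = U_j \setminus U_{j+1}$ spans a graph of maximum degree at most $R$, and each of its vertices has at most $2k$ neighbours in $U_{j+1}$.

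Next, let $S_0 = V$. By Lemma \ref{Basic}(a), $\Psi'(S_0) \leq L^{-14} \cdot 4h/\theta' = 4h/L^2$. Since $4h/L^2 + 32Jh/L^4 \leq h/L$, we may apply Lemma \ref{DRC} repeatedly to define $S_{j+1} = S_j^+$ for all $j < J$.

We embed $W_j$ into $S_j$ for $j = J-1, \dots, 0$ in turn. When we reach $W_j$, the set $U_{j+1}$ has been mapped into $S_{j+1}$. The candidate set of $v \in W_j$ is the set of vertices in $S_j$ adjacent to the images of all embedded neighbours of $v$. By Lemma \ref{DRC}, it initially has $\Psi \leq h/4$.

Embed $W_j$ in a degeneracy order, requiring that each new image raises the potential of the candidate set of each later neighbour in $W_j$ by at most $32\theta L$. All of these potentials then stay below $h/4 + 32k\theta L \leq h/2$. By Lemma \ref{Basic}(a), the current vertex has at least $e^{-h/2}|V|$ candidates. By Lemma \ref{Step}, our requirement excludes at most $2e^{-h} R|V| = e^{-h/2}|V|/2$ of them. At least $e^{2k - h/2}/2 \geq e^k$ candidates remain, so one of them is unused and the embedding can continue.
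\end{proof}

\section{Ramsey numbers} \label{MainSection}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\ell_0$ be a sufficiently large absolute constant. Replacing $\ell$ by $\max\{\ell, \ell_0\}$ only affects $C$, so we may assume that $\ell \geq \ell_0$. Set
\[L = 4 \log \ell, \qquad k = d + \log n + \ell, \qquad N = \exp(30000 k L \log^2 L).\]
Then $L \geq L_0$, $k \geq L^4$ and $N \leq e^{kL^2}$. Since $\ell \leq \ell_0 + d$, we also have $k = O(d + \log n)$, so it suffices to show that $r(H) \leq N$. Suppose that $K_N$ is two-coloured with no monochromatic copy of $H$.

Let $\delta_1 = L^{-14}/200$ and $K_1 = 16 k \log L$. By Lemma \ref{Greedy}, no set of at least $e^{K_1}$ vertices is $(K_1, \delta_1)$-dense in either colour. We apply Lemma \ref{Halving}, noting that $c_1 = 10K_1 \log(1/\delta_1) \leq 2400 k \log^2 L$. It shows that every set $U$ with $|U| \geq e^{c_1 + K_1}$ has a subset $W$, with $|W| \geq e^{-c_1}|U| \geq e^{2k}$, in which one colour is $L^{-14}$-complete.

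By Theorem \ref{Embed}, this colour is not $(k, e^{-L})$-dense on $W$. Hence it is not $(c_1 + k, e^{-L})$-dense on $U$. Writing $K_2 = 2500 k \log^2 L$, we have shown that no set of at least $e^{K_2}$ vertices is $(K_2, e^{-L})$-dense in both colours.

Now apply Lemma \ref{Halving} a second time, with $\delta = e^{-L} = \ell^{-4}$. Since $200\ell^{-4} \leq \ell^{-3}$, we obtain a set $W'$ in which one colour is $\ell^{-3}$-complete and
\[\log |W'| \geq \log N - 10K_2L = 5000 k L \log^2 L \geq C_1(d + \log n + \ell \log \ell).\]
By Lemma \ref{Finish}, $W'$ contains a monochromatic copy of $H$. This contradiction completes the proof.
\end{proof}

\section{Conclusion}

The conjecture (\ref{Conj}) remains open. Our main loss comes from the second use of Lemma \ref{Halving}, where about $\log \ell$ rounds are spent turning sparse pairs into a sparse set. A natural next step would be to work with the pairs directly.

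\begin{problem}
Show that $\log r(H) = o((d + \log n) \log \log n)$, uniformly over all graphs $H$ with $n$ vertices and degeneracy $d$.
\end{problem}

Our argument also depends on there being only two colours, since it uses the fact that a set which is sparse in one colour is nearly complete in the other. The results of \cite{DS} suggest that this restriction should be unnecessary.

\begin{problem}
Prove an analogue of Theorem \ref{Main} for three or more colours.
\end{problem}

\begin{thebibliography}{99}

\bibitem{BMSW} D. Brada\v{c}, P. Morawski, B. Sudakov and Y. Wigderson, Ordered Ramsey numbers of graphs with $m$ edges, arXiv:2412.17599.

\bibitem{CGMS} M. Campos, S. Griffiths, R. Morris and J. Sahasrabudhe, An exponential improvement for diagonal Ramsey, arXiv:2303.09521.

\bibitem{CL} W. Chen and Q. Lin, Ramsey numbers of degenerate graphs: a single-exponential bound, arXiv:2612.04043.

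\bibitem{C13} D. Conlon, The Ramsey number of dense graphs, arXiv:0907.2657.

\bibitem{CFS15} D. Conlon, J. Fox and B. Sudakov, Recent developments in graph Ramsey theory, in {\it Surveys in Combinatorics 2015}, Cambridge Univ. Press, 2015, 49--118.

\bibitem{DS} N. Dragani\'c and B. Sudakov, Ramsey numbers of sparse graphs: the power of many cliques, arXiv:2612.02430.

\bibitem{E47} P. Erd\H{o}s, Some remarks on the theory of graphs, {\it Bull. Amer. Math. Soc.} {\bf 53} (1947), 292--294.

\bibitem{ES35} P. Erd\H{o}s and G. Szekeres, A combinatorial problem in geometry, {\it Compositio Math.} {\bf 2} (1935), 463--470.

\bibitem{ES72} P. Erd\H{o}s and E. Szemer\'edi, On a Ramsey type theorem, {\it Period. Math. Hungar.} {\bf 2} (1972), 295--299.

\bibitem{FS09} J. Fox and B. Sudakov, Two remarks on the Burr--Erd\H{o}s conjecture, {\it European J. Combin.} {\bf 30} (2009), 1630--1645.

\bibitem{FS11} J. Fox and B. Sudakov, Dependent random choice, {\it Random Structures Algorithms} {\bf 38} (2011), 68--99.

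\bibitem{GRR00} R. L. Graham, V. R\"odl and A. Ruci\'nski, On graphs with linear Ramsey numbers, {\it J. Graph Theory} {\bf 35} (2000), 176--192.

\bibitem{L17} C. Lee, Ramsey numbers of degenerate graphs, {\it Ann. of Math.} {\bf 185} (2017), 791--829.

\bibitem{L16} S. Lovett, Communication is bounded by root of rank, {\it J. ACM} {\bf 63} (2016), Article 1.

\bibitem{S11} B. Sudakov, A conjecture of Erd\H{o}s on graph Ramsey numbers, {\it Adv. Math.} {\bf 227} (2011), 601--609.

\end{thebibliography}

\end{document}
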